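\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\Hol}{\mathrm{Hol}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Crit}{\mathrm{Crit}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\re}{\operatorname{Re}}
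\newcommand{\sm}{\mathrm{sm}}
\newcommand{\tB}{\widetilde{B}}

\begin{document}

\title{\scshape Segal's theorem for hypersurfaces of low degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Segal showed that the holomorphic maps from a curve to projective space approximate the continuous ones, with an accuracy that grows with the degree. Cohen, Jones and Segal proposed that many other targets behave in the same way. We prove this for every smooth hypersurface of degree $e\geq3$ in $\PP^N$ with $N\geq 2e^2$, in every genus, on homotopy groups and in a linear range. We also prove it when the source is an arbitrary smooth projective variety, provided $N$ exceeds an explicit bound which is polynomial in $e$.
\end{abstract}

\section{Introduction}

A sequence of moduli spaces can often be understood by mapping it to spaces of continuous sections and showing that the maps become better and better approximations. For configuration spaces this is McDuff's scanning theorem \cite{Mc}. Miller and Palmer \cite{MP} extended it to oriented configuration spaces, which are not assembled from local data. Segal \cite{Se} applied the method to spaces of rational functions. In each of these cases a point of the moduli space is ultimately a collection of particles, and the proof works by adding particles. This paper proves a theorem of the same kind for spaces in which no such description is available: spaces of holomorphic maps to a hypersurface.

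\paragraph{Background.}
Let $Z$ be a smooth connected complex projective variety, let $X\subseteq\PP^N$ be a smooth subvariety and let $c\in H^2(Z;\Z)$. We write $\Hol_c(Z,X)\subseteq\Map_c(Z,X)$ for the spaces of holomorphic and of continuous maps which pull the hyperplane class back to $c$. When $Z$ is a curve, $c$ is an integer, the degree.

\begin{theorem}[\cite{Se}]
If $C$ has genus $g$, then $\Hol_\ell(C,\PP^N)\to\Map_\ell(C,\PP^N)$ is a homology equivalence up to dimension $(\ell-2g)(2N-1)$.
\end{theorem}

Analogous results are known for Grassmannians \cite{Ki}, flag manifolds \cite{BHMM}, toric varieties \cite{Gu} and other targets with a dense orbit of a solvable group \cite{BHM}. There is also recent work on quartic del Pezzo surfaces \cite{DLTT}. Mostovoy \cite{Mo} and Aumonier \cite{Au2} treat maps to projective space from sources of higher dimension. Cohen, Jones and Segal \cite{CJS} put forward a general picture in which Segal's theorem holds for targets with enough rational curves. This expectation is now usually called the Cohen--Jones--Segal conjecture.

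Hypersurfaces of low degree are its basic test case, and the closest earlier work on them is that of Browning and Sawin \cite{BS}. They consider polynomial curves on a smooth affine hypersurface of degree $e$ in more than $2^e(e-1)$ variables. They construct a spectral sequence for the top compactly-supported $\ell$-adic cohomology, whose first page consists of sign-twisted cohomology of configuration spaces. This is the kind of group that occurs in the stable splittings of mapping spaces discussed in \cite{MP}. Their result does not show that the inclusion into the space of continuous maps is an equivalence in a range.

\paragraph{Hypersurfaces.}
Our first result does so for projective hypersurfaces.

\begin{atheorem}\label{curves}
Let $X\subset\PP^N$ be a smooth hypersurface of degree $e\geq3$ with $N\geq2e^2$, and let $C$ be a smooth connected projective curve. There is an $\varepsilon>0$ such that the inclusion
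\[
\Hol_\ell(C,X)\longrightarrow\Map_\ell(C,X)
\]
is $\lfloor\varepsilon\ell\rfloor$-connected for all sufficiently large $\ell$.
\end{atheorem}

These targets have finite automorphism groups, and need not even be stably rational \cite{Sch}. The phenomenon is also not confined to curves.

\begin{atheorem}\label{general}
Let $Z$ be a smooth connected projective variety of dimension $k\geq 1$, let $A$ be a very ample line bundle on $Z$ of degree $\delta=A^k$, and let $c_0$ be the first Chern class of any holomorphic line bundle on $Z$. Let $X\subset\PP^N$ be a smooth hypersurface of degree $e\geq3$ with
\[
N\geq 6\cdot2^k(k+1)^3\,\delta^3\,e^{3k}.
\]
There is an $\varepsilon>0$ such that, for $c=c_0+d\,c_1(A)$ and all sufficiently large $d$, the inclusion $\Hol_c(Z,X)\to\Map_c(Z,X)$ is $\lfloor\varepsilon d\rfloor$-connected.
\end{atheorem}

In both cases the proof also shows that the scheme of maps is an irreducible local complete intersection of the expected dimension, with singular locus of codimension growing linearly with the degree. Irreducibility was proved by the circle method, for $N$ exponential in $e$, in \cite{BV} for $\PP^1$ and in \cite{HaL} for higher genus; see \cite{BY} for $\PP^2$.

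We treat free maps only, and not the based maps in terms of which \cite{CJS} is phrased. The bounds on $N$ are presumably far from optimal, and we do not reach all Fano hypersurfaces.

\paragraph{The method.}
Let $F$ be the equation of $X$. A map to $X$ is a tuple $f$ of sections of a line bundle $L$, without common zeros, such that $F(f)=0$. We replace this equation by the inequality $\re\alpha(F(f))\geq0$, where $\alpha$ is an auxiliary linear functional on $H^0(L^e)$, and sort the functionals by a rank. This is a topological form of the geometric circle method of \cite{BS}. Functionals of large rank contribute nothing in a range of degrees, because the critical locus of $\alpha\circ F$ is small. The use of this critical locus goes back to Pugin and Sawin \cite{Sa}. Estimates like Lemma \ref{curveadm} belong to that circle of ideas, and we claim no priority for a quadratic threshold in questions of irreducibility or point counting on curves.

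Functionals of small rank are supported on finite subschemes of $Z$, and this is how configuration spaces enter. The main new step is to embed Vassiliev's resolution \cite{Va} of a discriminant into the space of pairs $(f,\alpha)$, and to show that the complement is negligible. The discriminant consists of the $f$ which meet a spine of $\PP^N\smallsetminus X$. Avoiding the spine is an open condition, so it satisfies a known $h$-principle \cite{Au1}. In this way we compare the two spaces through the inclusion map itself, and no differential has to be computed.

\paragraph{Outline.}
In \S\ref{tools} we recall two connectivity theorems and construct the spine. In \S\ref{models} we set up models for the spaces of maps and describe the functionals of small rank. In \S\ref{comparison} we prove a comparison theorem under two hypotheses on dimensions. These are verified for curves in \S\ref{scurves} and for general sources in \S\ref{sgeneral}.

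\section{Two connectivity theorems and a spine}\label{tools}

Homology and cohomology have integer coefficients, and $\dim$ means complex dimension unless written $\dim_\R$. For a locally compact semialgebraic set $\cY$, let $\cd\cY$ be the largest $j$ with $H^j_c(\cY)\neq0$, or $-\infty$ if there is none. Then $\cd\cY\leq\dim_\R\cY$, and closed half-spaces and closed orthants of positive dimension have $\cd=-\infty$.

We use two standard facts constantly. The first is the long exact sequence in $H^*_c$ of a closed subset and its complement. The second is that if all fibres of a semialgebraic map $\cY\to S$ have $\cd\leq j$, then $\cd\cY\leq j+\dim_\R S$. This follows from proper base change and the Leray spectral sequence.

\begin{proposition}\label{KM}
Let $G$ be a homogeneous polynomial on $\C^M$ whose critical locus has codimension at least $\gamma$, and let $E\subseteq\C^M$ be a linear subspace of codimension $\kappa$. Then
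\[
\cd\{f\in E\mid\re G(f)\geq0\}\leq2M-\max(\gamma,2\kappa).
\]
\end{proposition}

\begin{proof}
The bound $2M-2\kappa$ is the real dimension of $E$. The critical locus of $G|_E$ is a cone, and $\kappa$ further homogeneous equations cut it down to a subset of the critical locus of $G$. So its dimension $\sigma$ is at most $M-\gamma+\kappa$. The set $\{\re G<0\}\cap E$ is homotopy equivalent to the Milnor fibre of $G|_E$, which is $(\dim E-\sigma-2)$-connected by the theorem of Kato and Matsumoto \cite{KM}. Poincar\'e duality in $E$ gives $\cd\leq\dim E+\sigma\leq 2M-\gamma$.
\end{proof}

\begin{proposition}[\cite{HL,Ey}]\label{depth}
Let $Q$ be a complex local complete intersection of pure dimension $\nu$, and let $D\subset Q$ be a closed subvariety of dimension at most $\nu-j$. Then the pair $(Q,Q\smallsetminus D)$ is $(j-1)$-connected.
\end{proposition}

From now on $X=\{F=0\}\subset\PP^N$ is a smooth hypersurface of degree $e\geq3$, with $N\geq3$. Put $n=N+1$ and $Y=F^{-1}(0)\smallsetminus\{0\}\subset\C^n$. The gradient $\nabla F$ vanishes only at the origin, and $Y$ is $(n-3)$-connected \cite{Mi}.

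\begin{lemma}\label{spine}
There is a closed, $\C^*$-invariant, semialgebraic set $\Lambda\subset\C^n$ of real codimension $n-1$, with $\Lambda\cap F^{-1}(0)=\{0\}$, such that:
\begin{itemize}
\item[\textup{(a)}] the inclusion $Y\to\C^n\smallsetminus\Lambda$ is a homotopy equivalence;
\item[\textup{(b)}] the inclusion of $\Lambda_+=\{x\in\Lambda\mid F(x)\in\R_{>0}\}$ into $\{x\neq0\mid\re F(x)\geq0\}$ induces an isomorphism on $H^*_c$.
\end{itemize}
\end{lemma}

\begin{proof}
We first find a compact semialgebraic set $\Lambda_0\subset\PP^N\smallsetminus X$ of real dimension $N$ whose inclusion is a homotopy equivalence. For the Fermat hypersurface, take the image of Pham's deformation retract $\{x_i^e\geq0,\ \sum x_i^e=1\}$ of the Milnor fibre \cite[\S9]{Mi}. In general, Ehresmann's theorem gives a diffeomorphism of $\PP^N$ carrying the Fermat hypersurface to $X$. Approximate it by a Nash diffeomorphism \cite[Chapter 8]{BCR}, and take the image of the Fermat example.

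Let $\Lambda$ be the affine cone on $\Lambda_0$. By duality,
\[
H_j(\PP^N\smallsetminus\Lambda_0,X)\cong H^{2N-j}(\PP^N\smallsetminus X,\Lambda_0)=0.
\]
Both $X$ and $\PP^N\smallsetminus\Lambda_0$ are simply connected, so $X\to\PP^N\smallsetminus\Lambda_0$ is a homotopy equivalence. This gives (a).

Each set in (b) is the product of $\R_{>0}$ with its intersection with the unit sphere, which is compact. For the larger set, this intersection is a manifold with boundary whose interior is $F^{-1}(1)\times(-\frac\pi2,\frac\pi2)$. For the smaller set, it is the preimage of $\Lambda_0$ under the covering $F^{-1}(1)\to\PP^N\smallsetminus X$. So the inclusion of these compact sets is a homotopy equivalence.
\end{proof}

\section{Models for the spaces of maps}\label{models}

Fix $Z$, $k$, $A$, $\delta$ and $c_0$ as in Theorem \ref{general}, but without its assumption on $N$. Let $d$ be sufficiently large, let $c=c_0+d\,c_1(A)$, and let $B$ be the component of the Picard scheme of $Z$ consisting of line bundles of class $c$. We call a quantity \emph{large} if it is bounded below by a fixed positive multiple of $d$, for all sufficiently large $d$ and all $L\in B$.

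\subsection{Spaces of sections}

For $L\in B$ put
\[
V=H^0(L),\qquad V'=H^0(L^{e-1}),\qquad W=H^0(L^e),\qquad\V=V^n,
\]
and write $M=\dim\V$, $w=\dim W$ and $\nu=M-w$. The form $F$ defines a homogeneous map $F\colon\V\to W$. We use the following spaces.
\begin{itemize}
\item $U\subset\V$ is the open set of nowhere vanishing sections of $L^{\oplus n}$.
\item $U_\Lambda\subset U$ is the open set of sections that avoid $\Lambda$.
\item $Q=\{f\in\V\mid F(f)=0\}$, and $Q^\circ=Q\cap U\subset U_\Lambda$.
\item $Q^\sm\subseteq Q^\circ$ is the open set on which $dF\colon\V\to W$ is surjective.
\item $\Gamma(Y)\subset\Gamma(\C^n\smallsetminus\Lambda)$ are the spaces of continuous sections of $L^{\oplus n}$ with values in the indicated sets. By Lemma \ref{spine}(a) this inclusion is a weak equivalence.
\end{itemize}

After choosing a Poincar\'e bundle, these spaces form families over $B$ and over its universal cover $\tB$. We denote the total spaces by the subscripts $B$ and $\tB$. Since $\tB$ is a Euclidean space, we may identify all the line bundles over it with a single smooth line bundle. Thus $\Gamma(Y)_{\tB}=\tB\times\Gamma(Y)$.

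We have $\Hol_c(Z,X)=Q^\circ_B/\C^*$. The natural map $\Gamma(Y)_B/\C^*\to\Map_c(Z,X)$ is a weak equivalence, since both sides fibre over $\Map_c(Z,\PP^\infty)\simeq B\times B\C^*$ with fibre $\Gamma(Y)$. Our task is therefore to estimate the connectivity of
\begin{equation}\label{themap}
Q^\circ_{\tB}\longrightarrow\Gamma(Y).
\end{equation}

Choose a finite map $\pi\colon Z\to\PP^k$ given by sections of $A$. It is flat of degree $\delta$. Let $P=\C[x_0,\dots,x_k]$, regarded as a subring of $\bigoplus_iH^0(A^i)$, and put $r=(k+1)\delta$.

\begin{lemma}\label{generators}
There are constants $d_0$ and $i_0$ with the following property. Put $u=d-d_0$. For every $L\in B$, the bundle $L'=L\otimes A^{-u}$ is globally generated and has sections $h_1,\dots,h_r$ such that
\[
H^0(L'^j\otimes A^i)=\sum_{l=1}^rh_l^j\,P_i\qquad\text{and}\qquad H^{>0}(L'^j\otimes A^i)=0
\]
for all $j\in\{1,e-1,e\}$ and all $i\geq i_0$.
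\end{lemma}

\begin{proof}
The bundles $L'$ form a compact family which does not depend on $d$. Choose $d_0$ so that the sections of each $L'$ restrict onto every scheme-theoretic fibre of $\pi$. A finite-dimensional commutative $\C$-algebra is spanned by its $j$th powers. So, at any given finite set of points of $\PP^k$, the $j$th powers of $\delta$ general sections form a basis of $\pi_*L'^j$.

Choose $k+1$ such batches of sections in turn, each time using one point from every component of the locus where the previous sections fail to generate. This gives surjections $\cO^r\to\pi_*L'^j$. Now apply Serre vanishing. The constant $i_0$ can be chosen uniformly by semicontinuity and compactness.
\end{proof}

We fix two large integers,
\[
t=\Bigl\lfloor\frac{d}{2kr(2k+1)}\Bigr\rfloor\qquad\text{and}\qquad m=(2k+1)t.
\]
Then $u-krm\geq i_0$ and $2m\leq u$. In particular $V$, $V'$ and $W$ restrict onto every finite subscheme of length at most $2m$.

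\subsection{A truncated resolution}

Let $\cM_j$ be the space of non-negative measures on $Z$ supported on at most $j$ points, including the zero measure. It is a locally compact semialgebraic set of real dimension $(2k+1)j$, on which the total mass is a proper function.

Let $\Theta$ be either $\{0\}$ or $\Lambda$, and let $\theta$ be its real codimension, so $\theta$ is $2n$ or $n-1$. Define
\[
\cB_j(\Theta)=\{(f,\tau)\in\V\times\cM_j\mid f(y)\in\Theta\text{ for all }y\in\operatorname{supp}\tau\}.
\]
This is the cone on Vassiliev's truncated resolution. It contains the set of sections avoiding $\Theta$ as an open subset, and we call the closed complement $\partial_j(\Theta)$.

\begin{lemma}\label{resolution}
Let $\cY\to\V$ be a semialgebraic map. Let $\cY^{(j+1)}$ be the set of pairs consisting of a point of $\cY$ and a set of $j+1$ points of $Z$ at which the corresponding section lies in $\Theta$. Then
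\[
\cd\bigl(\cY\times_\V\partial_j(\Theta)\bigr)\leq\dim_\R\cY^{(j+1)}+j.
\]
If $\cY\subseteq\V$ and $j\leq m$, the right-hand side is less than $2M-(j+1)(\theta-2k-1)$.
\end{lemma}

\begin{proof}
Stratify $\cY$ compatibly with the condition that $f^{-1}(\Theta)$ has more than $j$ points. Where it has between $1$ and $j$ points, the fibre of $\partial_j(\Theta)$ is a closed orthant, so these strata contribute nothing. Over the remaining strata, the support of $\tau$ can be enlarged to a set of $j+1$ points of $f^{-1}(\Theta)$, and this gives the bound on the dimension. For the last sentence, note that sections take arbitrary values at any $j+1$ points.
\end{proof}

The next statement is essentially a case of Aumonier's $h$-principle \cite{Au1}. We include the argument because we need it in families.

\begin{proposition}\label{open}
If $n>2k+2$, then $(U_\Lambda)_{\tB}\to\Gamma(\C^n\smallsetminus\Lambda)$ is a homology isomorphism in a large range of degrees.
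\end{proposition}

\begin{proof}
Let $q\colon\mathbf E\to S$ be a bundle of finite-dimensional complex affine spaces of sections, over a Euclidean space. Assume that each fibre is semialgebraic and takes arbitrary values at any $m+1$ points. Let $\mathbf E_\Lambda$ be the open set of sections avoiding $\Lambda$. We claim that the inclusion of a fibre of $\mathbf E_\Lambda\to S$ is a homology isomorphism in a large range, which is independent of $\mathbf E$.

Form $\cB_m(\Lambda)$ fibrewise. The stratum where $\tau$ has exactly $j$ atoms is an affine bundle over the product of $S$ with a fixed space, namely the space of measures with $j$ atoms labelled by points of $\Lambda$. So the direct image with compact supports of the constant sheaf on $\cB_m(\Lambda)$ has locally constant cohomology sheaves on $S$. By Lemma \ref{resolution}, applied in each fibre, the same holds for $\mathbf E_\Lambda$ in the top $(m+1)(n-2k-2)$ degrees. The claim now follows from the Leray spectral sequence and Poincar\'e duality.

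Taking $\mathbf E=\V_{\tB}$ reduces the proposition to a single $L$. For this $L$, let $\V_j$ be the image of $\bigl(H^0(L\otimes A^j)\otimes\overline{H^0(A^j)}\bigr)^n$ in the space of continuous sections, under contraction with the Fubini--Study metric. These spaces increase with $j$, starting from $\V_0=\V$, and their union is dense by the Stone--Weierstrass theorem. Hence the homology of $\Gamma(\C^n\smallsetminus\Lambda)$ is the colimit of that of $(\V_j)_\Lambda$. Now apply the claim to $\V_j\to\V_j/\V$.
\end{proof}

\subsection{Functionals of small rank}

For $\alpha\in W^*$, let $\rho(\alpha)$ be the rank of the bilinear form
\[
V\times V'\to\C,\qquad(v,v')\mapsto\alpha(vv'),
\]
and let $V_\alpha\subseteq V$ and $V'_\alpha\subseteq V'$ be its two kernels. Put $\Sigma_\rho=\{\alpha\mid\rho(\alpha)=\rho\}$. The critical locus of the polynomial $\alpha\circ F$ on $\V$ is
\[
\Crit(\alpha)=\{f\in\V\mid\partial_iF(f)\in V'_\alpha\text{ for all }i\}.
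\]
Thus a point of $Q^\circ$ lies outside $Q^\sm$ exactly when it lies in $\Crit(\alpha)$ for some $\alpha\neq0$.

The following is a version of a theorem of Buczy\'nska and Buczy\'nski \cite{BB}.

\begin{lemma}\label{small}
If $\rho(\alpha)\leq m$, there is a finite subscheme $R\subset Z$ of length $\rho(\alpha)$ such that $\alpha$ descends to $H^0(L^e|_R)$ and annihilates no nonzero submodule of it. Moreover $V_\alpha=H^0(I_R\otimes L)$ and $V'_\alpha=H^0(I_R\otimes L^{e-1})$.
\end{lemma}

\begin{proof}
For each $l$, the functional $p\mapsto\alpha(h_l^ep)$ on $P_{eu}$ defines a graded quotient of $P$ whose Hilbert function satisfies $H(i)=H(eu-i)$. We have $H(u)\leq\rho(\alpha)\leq m\leq u$. By Macaulay's bound \cite{Gr}, $H(i)\leq m$ for all $i\geq u$, and so by symmetry $H(j)\leq m$ for $j=rm$.

Intersecting the $r$ kernels and using Lemma \ref{generators}, we get a subspace $J\subseteq P_j$ of codimension at most $j$ such that $\alpha$ annihilates $J\cdot H^0(L^e\otimes A^{-j})$. Any $j+1$ points impose independent conditions on $P_j$, so the base locus of $J$ is finite. Therefore $k$ general elements of $J$ cut out a finite complete intersection $R'\subset Z$.

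Twist the Koszul resolution of $I_{R'}$ by $L$, $L^{e-1}$ or $L^e$. Its terms have no higher cohomology, because $u-kj\geq i_0$. It follows that $V$, $V'$ and $W$ restrict onto $R'$, and that $H^0(I_{R'}\otimes L^e)\subseteq J\cdot H^0(L^e\otimes A^{-j})$. So $\alpha$ descends to $R'$.

Let $R\subseteq R'$ be defined by the largest submodule that $\alpha$ annihilates. Then $\alpha$ gives a perfect pairing between $H^0(L|_R)$ and $H^0(L^{e-1}|_R)$, and all the assertions follow.
\end{proof}

\begin{definition}
A pair of real numbers $a,s\geq2$ is \emph{admissible} if, for all sufficiently large $d$, all $L\in B$, all $\alpha\in W^*$ and all $\rho$,
\[
\codim_\V\Crit(\alpha)\geq\frac{n\,\rho(\alpha)}{a}\qquad\text{and}\qquad\dim\Sigma_\rho\leq s\rho.
\]
\end{definition}

\section{The comparison theorem}\label{comparison}

Throughout this section we assume that $(a,s)$ is admissible and that
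\begin{equation}\label{ineq}
n>a(2s+1),\qquad 2n>(2k+1)(2s+1),\qquad n>2as+k+3.
\end{equation}
In particular $n\geq2k+4$.

\begin{theorem}\label{main}
Suppose in addition that $\nu-\dim(Q^\circ\smallsetminus Q^\sm)$ is large. Then the connectivity of $\Hol_c(Z,X)\to\Map_c(Z,X)$ is large.
\end{theorem}

The proof takes place in the space
\[
\cA=\{(f,\alpha)\in\V\times W^*\mid\re\alpha(F(f))\geq0\}.
\]
Its fibre over $f$ is $W^*$ if $f\in Q$, and a closed half-space otherwise. So for every $\cY\to\V$, restriction to $Q$ gives an isomorphism
\begin{equation}\label{fourier}
H^j_c(\cY\times_\V\cA)\cong H^{j-2w}_c(\cY\times_\V Q).
\end{equation}
Let $\cA_{\leq m}$ and $\cA_{>m}$ be the closed and open subsets on which $\rho(\alpha)\leq m$ and $\rho(\alpha)>m$ respectively. A superscript $\circ$ denotes the part lying over $U$.

Let $\cC$ be the part of $\cB_m(\Lambda)$ lying over $U$. If $(f,\tau)\in\cC$, then $F(f)$ is nonzero on the support of $\tau$. So we may define a functional $\alpha\in W^*$ by
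\[
\alpha(\phi)=\int_Z\frac{\phi}{F(f)}\,d\tau.
\]
It has rank at most $m$, and $\alpha(F(f))$ is the total mass of $\tau$. The resulting map $\cC\to\cA^\circ_{\leq m}$ is therefore proper. It is injective because $W$ separates any $2m$ points. We regard $\cC$ as a closed subset of $\cA^\circ_{\leq m}$.

Call a set $\cY$ \emph{negligible} if $2M-\cd\cY$ is large. If two of a set, a closed subset and its complement are negligible, then so is the third. The proof of Theorem \ref{main} has three ingredients, none of which uses the hypothesis on $Q^\sm$.

\begin{lemma}\label{inputs}\leavevmode
\begin{itemize}
\item[\textup{(a)}] If $V_1\subseteq V$ is a subspace of codimension $\kappa$, then $\dim(Q\cap V_1^n)\leq\nu-(n-2as)\kappa$.
\item[\textup{(b)}] The set $\cA^\circ_{>m}$ is negligible.
\item[\textup{(c)}] The set $\cA^\circ_{\leq m}\smallsetminus\cC$ is negligible.
\end{itemize}
\end{lemma}

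We deduce the theorem first and prove the lemma afterwards.

\begin{proof}[Proof of Theorem \ref{main}]
The part of $\cC$ over $U_\Lambda$ is $U_\Lambda\times\{0\}$. So there is a commutative square
\[
\begin{array}{ccc}
H^j_c(U_\Lambda\times_\V\cA)&\longrightarrow&H^j_c(\cA^\circ)\\[2pt]
\downarrow&&\downarrow\\[2pt]
H^j_c(U_\Lambda)&\longrightarrow&H^j_c(\cC)
\end{array}
\]
in which the horizontal maps are extensions by zero and the vertical maps are restrictions. The top map is an isomorphism, since by \eqref{fourier} both groups are $H_c^{j-2w}(Q^\circ)$. The right-hand map is an isomorphism in a large range of degrees below $2M$, by Lemma \ref{inputs}(b) and (c). So is the bottom map, by Lemma \ref{resolution}. Hence the same is true of the left-hand map
\begin{equation}\label{gysin}
H^{j-2w}_c(Q^\circ)\longrightarrow H^j_c(U_\Lambda).
\end{equation}

We now identify this map. Consider the set $\{(\phi,\alpha)\mid\re\alpha(\phi)\geq0\}\subset W\times W^*$. The direct image with compact supports of its constant sheaf, on $W$, is $\Z_{\{0\}}[-2w]$. Restriction to $\alpha=0$ gives a morphism $\Z_{\{0\}}[-2w]\to\Z_W$. Projecting to $W^*$ shows that this morphism is an isomorphism on $H^*_c(W;-)$, so it is the Thom class of the origin, up to sign. By base change, \eqref{gysin} is induced by the pullback of this class along $F$. Its restriction to $H^*_c(Q^\sm)$ is therefore the Gysin map of the submanifold $Q^\sm\subset U_\Lambda$.

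By hypothesis, $H^*_c(Q^\sm)\to H^*_c(Q^\circ)$ is an isomorphism in a large range of degrees below $2\nu$. By Poincar\'e duality, the inclusion $Q^\sm\to U_\Lambda$ is then a homology isomorphism in a large range.

The manifolds $Q^\sm_{\tB}$ and $(U_\Lambda)_{\tB}$ are submersive over $\tB$, and we have just compared their fibres. The Leray spectral sequences with compact supports, together with Poincar\'e duality, give the same comparison for the total spaces. By Proposition \ref{open}, the map $Q^\sm_{\tB}\to\Gamma(Y)$ is a homology isomorphism in a large range.

Lemma \ref{inputs}(a) with $\kappa=0$ shows that $Q_B$ is a local complete intersection of pure dimension $\nu+\dim B$. By Proposition \ref{depth}, the connectivity of $Q^\sm_{\tB}\to Q^\circ_{\tB}$ is large. So \eqref{themap} is a homology isomorphism in a large range.

It remains to see that both sides of \eqref{themap} are simply connected. For $\Gamma(Y)$ this holds because $Y$ is $(2k+1)$-connected. The space $Q_{\tB}$ is contractible, by scaling. Apply Lemma \ref{inputs}(a) to the sections vanishing at a point, and let the point vary. This shows that $Q_B\smallsetminus Q_B^\circ$ has codimension at least $n-2as-k\geq3$. So $Q^\circ_{\tB}$ is simply connected, by Proposition \ref{depth}. Whitehead's theorem finishes the proof.
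\end{proof}

Note that $Q^\sm_B$ has been shown to be connected and dense in $Q_B^\circ$. This gives the irreducibility mentioned in the introduction.

\begin{proof}[Proof of Lemma \ref{inputs}\textup{(a)}]
By \eqref{fourier},
\[
\cd(V_1^n\times_\V\cA)=2w+2\dim(Q\cap V_1^n).
\]
On the other hand, we may project to $W^*$, stratify by rank and apply Proposition \ref{KM} to the fibres. The same number is then at most
\[
\max_\rho\Bigl(2s\rho+2M-\max\bigl(n\rho/a,\,2n\kappa\bigr)\Bigr).
\]
As a function of $\rho$, this expression increases up to $\rho=2a\kappa$ and decreases afterwards, because $n/a>2s$. Its value there is $2M-2(n-2as)\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{inputs}\textup{(b)}]
Write $\cB=\cB_t(\{0\})$ and $\partial=\partial_t(\{0\})$. We show that three sets are negligible.

First consider $\cA_{>m}\times_\V\cB$, and project it to $W^*\times\cM_t$. The fibre over $(\alpha,\tau)$ is the set where $\re\alpha(F(f))\geq0$ inside a linear subspace of $\V$. By Proposition \ref{KM},
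\[
2M-\cd(\cA_{>m}\times_\V\cB)\geq\min_{\rho>m}\,(n/a-2s)\rho-(2k+1)t\geq(n/a-2s-1)m.
\]

Second consider $\cA\times_\V\partial$. The sections of $L$ vanishing at $t+1$ given points form a subspace of codimension $t+1$. So \eqref{fourier}, Lemma \ref{resolution} with $\cY=Q$, and part (a) give
\[
2M-\cd(\cA\times_\V\partial)\geq(t+1)\bigl(2(n-2as)-2k-1\bigr).
\]

Third, Lemma \ref{resolution} with $\cY=\cA_{\leq m}$ gives
\begin{equation}\label{third}
2M-\cd(\cA_{\leq m}\times_\V\partial)\geq t(2n-2k-1)-2sm=t\bigl(2n-(2k+1)(2s+1)\bigr).
\end{equation}

All three bounds are large by \eqref{ineq}. The second and third show that $\cA_{>m}\times_\V\partial$ is negligible. Its complement in $\cA_{>m}\times_\V\cB$ is $\cA^\circ_{>m}$, which is therefore negligible too.
\end{proof}

\begin{proof}[Proof of Lemma \ref{inputs}\textup{(c)}]
Fix $\alpha$ with $\rho(\alpha)\leq m$, and let $R$ be given by Lemma \ref{small}. The fibre of $\cA^\circ_{\leq m}\smallsetminus\cC$ over $\alpha$ has the form $\{f\in U\mid f|_R\in E\}$, where $E$ is a locally closed set of nowhere vanishing sections of $L^{\oplus n}|_R$. We claim that
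\begin{equation}\label{local}
H^*_c(E)=0.
\end{equation}
If $\alpha=0$ then $E$ is empty, so assume that $\alpha\neq0$.

Suppose that $R$ is not reduced at a point $y$. Then $\alpha$ does not occur in $\cC$, and $E$ is the set of all nowhere vanishing $x$ with $\re\alpha(F(x))\geq0$. Trivialize $L$ near $y$, and choose a nonzero element $\sigma$ of the socle of $\cO_{R,y}$. It lies in the maximal ideal, so $\sigma^2=0$. It spans an ideal, so $\alpha(\sigma)\neq0$. For $v\in\C^n$ we have
\[
\alpha\bigl(F(x+\sigma v)\bigr)=\alpha(F(x))+\alpha(\sigma)\,\nabla F(x(y))\cdot v,
\]
and $\nabla F(x(y))\neq0$. So $E$ meets each orbit of this action of $\C^n$ in a closed half-space, which proves \eqref{local}.

Suppose instead that $R$ is reduced. We can trivialize $L$ on $R$ so that $\alpha(\phi)=\sum_{y\in R}\phi(y)$. Then $(f,\alpha)\in\cC$ exactly when $f(y)\in\Lambda_+$ for all $y\in R$. Consider the closed inclusions
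\[
\Lambda_+^R\ \subset\ \{x\neq0\mid\re F(x)\geq0\}^R\ \subset\ \Bigl\{(x_y)\in(\C^n\smallsetminus\{0\})^R\ \Big|\ \sum_y\re F(x_y)\geq0\Bigr\}.
\]
The set $E$ is the complement of the first term in the third. The first inclusion is an isomorphism on $H^*_c$, by Lemma \ref{spine}(b) and the K\"unneth theorem.

Stratify the complement of the second inclusion by the signs of the numbers $\re F(x_y)$. On each stratum some of these are negative, and hence some are positive. Let $\R_{>0}$ act by simultaneously scaling those $x_y$ for which the sign is positive. Each orbit meets the stratum in a closed half-line, so the stratum has $H^*_c=0$. This proves \eqref{local} in the reduced case.

Now let $\cY=\{f\in\V\mid f|_R\in E\}$, and consider $\cY\times_\V\cB_t(\{0\})$. The stratum where $\tau$ has exactly $j$ atoms is a complex affine bundle over the product of $E$ with the space of measures having $j$ atoms in $Z\smallsetminus R$. Here we use that $m+t\leq2m$. By \eqref{local} and the K\"unneth theorem, every such stratum has $H^*_c=0$. Lemma \ref{resolution} then gives
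\[
2M-\cd(\cY\cap U)\geq t(2n-2k-1).
\]
Finally let $\alpha$ vary. The functionals of rank at most $m$ form a set of real dimension at most $2sm$. So we obtain the lower bound in \eqref{third}, which is large.
\end{proof}

\section{Curves}\label{scurves}

Let $Z=C$ be a curve of genus $g$, and write $\ell=\deg L$. We may take $\ell$ to be as large as we wish. We use the classical fact that, in characteristic zero, a linear system of vector space dimension $j$ has vanishing orders $0,1,\dots,j-1$ at a general point of $C$.

\begin{lemma}\label{curveadm}
Every pair $(a,s)$ with $a>e-1$ and $s>e$ is admissible.
\end{lemma}

\begin{proof}
At every point, the vanishing order of $\nabla F(f)$ is $e-1$ times that of $f$.

Suppose that $\rho=\rho(\alpha)\leq m$. By Lemma \ref{small}, $f\in\Crit(\alpha)$ means that $\nabla F(f)$ vanishes on a divisor $R$ of degree $\rho$. This forces $f$ to vanish on a fixed subdivisor of degree at least $\rho/(e-1)$. So $\codim\Crit(\alpha)\geq n\rho/(e-1)$. The same lemma gives $\dim\Sigma_\rho\leq2\rho$.

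For arbitrary $\rho$, choose a general point $y$, and put
\[
j=\dim V'_\alpha=(e-1)\ell+1-g-\rho.
\]
No nonzero element of $V'_\alpha$ vanishes to order $j$ at $y$. So the cone $\Crit(\alpha)$ meets the subspace $H^0\bigl(L(-\lceil j/(e-1)\rceil y)\bigr)^n$ only in $0$. By Riemann--Roch,
\[
\codim\Crit(\alpha)\geq n\Bigl(\frac{\rho}{e-1}-g\Bigr).
\]

The tangent space to $\Sigma_\rho$ at $\alpha$ annihilates the product $V_\alpha V'_\alpha$. If $V_\alpha\neq0$, then vanishing orders at $y$ show that $\dim V_\alpha V'_\alpha\geq\dim V_\alpha+\dim V'_\alpha-1$, and so $\dim\Sigma_\rho\leq2\rho+g$. If $V_\alpha=0$, then $\rho=\ell+1-g$ and $\dim\Sigma_\rho\leq w\leq e\rho+eg$.

When $\rho>m$, the terms involving $g$ are absorbed by the strict inequalities $a>e-1$ and $s>e$.
\end{proof}

\begin{lemma}\label{curveobs}
If $\alpha\neq0$ and $\Crit(\alpha)$ meets $U$, then $\rho(\alpha)\geq\ell+1-3g$.
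\end{lemma}

\begin{proof}
Otherwise $\dim V_\alpha\geq2g+1$, so the base divisor $D$ of $V_\alpha$ has degree at most $\ell-2g$. Choose $v_1,v_2\in V_\alpha$ whose divisors $D_1,D_2$ have greatest common divisor $D$. The functional $\alpha$ annihilates $v_iV'=H^0(L^e(-D_i))$. These two spaces span $H^0(L^e(-D))$, because $L^e(D-D_1-D_2)$ has degree at least $(e-2)\ell>2g-2$. So $\alpha$ descends to $H^0(L^e|_D)$.

Let $f\in\Crit(\alpha)\cap U$. The sections $\partial_iF(f)$ have no common zero, and $V$ restricts onto $D$. Hence $\sum_i\partial_iF(f)V$ restricts onto $H^0(L^e|_D)$. But $\alpha$ annihilates this space, so $\alpha=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
We have $k=1$ and $n\geq2e^2+1$. For $(a,s)=(e-1,e)$, the inequalities \eqref{ineq} and the inequality $n/a>2e$ all hold strictly. So they also hold for some admissible pair, by Lemma \ref{curveadm}. Lemma \ref{curveobs} gives
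\[
\dim(Q^\circ\smallsetminus Q^\sm)\leq w+M-\frac{n(\ell+1-3g)}{a}.
\]
Since $w\leq e\ell+1$, the number $\nu-\dim(Q^\circ\smallsetminus Q^\sm)$ is at least $(n/a-2e)\ell$ minus a constant, so it is large. Now apply Theorem \ref{main}, letting $c_0$ run over the finitely many residues modulo $\deg A$.
\end{proof}

\section{Sources of higher dimension}\label{sgeneral}

We return to a general $Z$. Initial monomials now take the place of vanishing orders. We use a monomial order on $P$ with $x_0$ the smallest variable.

\begin{lemma}\label{genadm}
The pair $a=r(e-1)^k$, $s=2r(2e)^k$ is admissible.
\end{lemma}

\begin{proof}
Let $\rho=\rho(\alpha)$, and define
\[
J_l=\{p\in P_u\mid h_lp\in V_\alpha\},\qquad K_l=\{p\in P_{(e-1)u}\mid h_l^{e-1}p\in V'_\alpha\}.
\]
Each of these has codimension at most $\rho$. By Lemma \ref{generators}, some $K_l$ has codimension at least $\rho/r$.

Fix such an $l$. In general coordinates, the initial space of $K_l$ is Borel-fixed, by Galligo's theorem \cite{Gr}. So the set of monomials outside it is closed under replacing a factor $x_i$ by $x_0$. Given a monomial outside it, round the exponents of $x_1,\dots,x_k$ down to multiples of $e-1$, and add the remainders to the exponent of $x_0$. The result is an $(e-1)$st power, and this operation is at most $(e-1)^k$-to-one. So there are at least $\rho/a$ monomials $\mu\in P_u$ such that $\mu^{e-1}$ is not an initial monomial of $K_l$. Let $T$ be their span.

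Let $p\in T^n$ be nonzero, with leading term $\mu\cdot x$, where $x\in\C^n\smallsetminus\{0\}$. The leading term of $\nabla F(p)$ is $\mu^{e-1}\cdot\nabla F(x)$, which is nonzero. So some $\partial_iF(p)$ is not in $K_l$, and therefore $h_lp\notin\Crit(\alpha)$. Thus the cone $\Crit(\alpha)$ meets $(h_lT)^n$ only in $0$, and its codimension is at least $n\rho/a$.

The tangent space to $\Sigma_\rho$ at $\alpha$ annihilates $V_\alpha V'_\alpha$, which contains $\sum_lh_l^eJ_lK_l$. Since $W=\sum_lh_l^eP_{eu}$, it is enough to show that each $J_lK_l$ has codimension at most $2(2e)^k\rho$ in $P_{eu}$.

Factor every monomial $x^\beta$ of degree $eu$ as $x^{\beta'}x^{\beta''}$, where $x^{\beta'}$ has degree $u$ and each $\beta'_i$ is $\beta_i/e$ rounded up or down. The map $\beta\mapsto\beta'$ is at most $(2e-1)^k$-to-one. The map $\beta\mapsto\beta''$ is at most $3^k$-to-one, since $e\geq3$. If $x^\beta$ is not an initial monomial of $J_lK_l$, then either $x^{\beta'}$ is not an initial monomial of $J_l$, or $x^{\beta''}$ is not one of $K_l$. So the codimension is at most $((2e-1)^k+3^k)\rho$.
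\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Take $(a,s)$ as in Lemma \ref{genadm}. The bound on $N$ gives $n>3a^2s$, which implies \eqref{ineq}. By Theorem \ref{main}, it remains to bound the dimension of $Q^\circ\smallsetminus Q^\sm$.

Suppose that $\alpha\neq0$ and that $\Crit(\alpha)$ meets $U$. Then $V'_\alpha$ has no base points, so $\rho=\rho(\alpha)>m$ by Lemma \ref{small}.

The set $\Crit(\alpha)$ is invariant under translation by $V_\alpha^n$. Indeed, such a translation changes $\partial_iF(f)$ by an element of $V_\alpha\cdot H^0(L^{e-2})$, and this space is contained in $V'_\alpha$. So the image of $\Crit(\alpha)$ in $(V/V_\alpha)^n$ has dimension at most $n\rho-n\rho/a$.

Since $Q$ is a cone, every fibre of $Q\to(V/V_\alpha)^n$ has dimension at most that of the fibre over $0$. By Lemma \ref{inputs}(a), this is at most $\nu-(n-2as)\rho$. Hence
\[
\dim\bigl(Q\cap\Crit(\alpha)\bigr)\leq\nu-(n/a-2as)\rho.
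\]
Letting $\alpha$ vary in $\Sigma_\rho$ adds at most $s\rho$. We conclude that
\[
\nu-\dim(Q^\circ\smallsetminus Q^\sm)\geq(n/a-2as-s)\,m,
\]
and this is large because $n>3a^2s$.
\end{proof}

{\small
\begin{thebibliography}{BHMM94}
\bibitem[Aum24]{Au2} A. Aumonier, \emph{The topology of spaces of holomorphic maps to projective space}, preprint (2024).
\bibitem[Aum25]{Au1} A. Aumonier, \emph{An $h$-principle for complements of discriminants}, Geom. Topol. 29 (2025).
\bibitem[BCR98]{BCR} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real algebraic geometry}, Springer (1998).
\bibitem[BHMM94]{BHMM} C. Boyer, J. Hurtubise, B. Mann and R. J. Milgram, \emph{The topology of the space of rational maps into generalized flag manifolds}, Acta Math. 173 (1994).
\bibitem[BHM01]{BHM} C. Boyer, J. Hurtubise and R. J. Milgram, \emph{Stability theorems for spaces of rational curves}, Internat. J. Math. 12 (2001).
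\bibitem[BS20]{BS} T. Browning and W. Sawin, \emph{A geometric version of the circle method}, Ann. of Math. 191 (2020).
\bibitem[BV17]{BV} T. Browning and P. Vishe, \emph{Rational curves on smooth hypersurfaces of low degree}, Algebra Number Theory 11 (2017).
\bibitem[BY25]{BY} T. Browning and S. Yamagishi, \emph{Rational surfaces on low degree hypersurfaces}, preprint (2025).
\bibitem[BB14]{BB} W. Buczy\'nska and J. Buczy\'nski, \emph{Secant varieties to high degree Veronese reembeddings, catalecticant matrices and smoothable Gorenstein schemes}, J. Algebraic Geom. 23 (2014).
\bibitem[CJS00]{CJS} R. Cohen, J. Jones and G. Segal, \emph{Stability for holomorphic spheres and Morse theory}, Contemp. Math. 258 (2000).
\bibitem[DLTT25]{DLTT} R. Das, B. Lehmann, S. Tanimoto and P. Tosteson, \emph{Homological stability and Manin's conjecture}, preprint (2025).
\bibitem[Eyr00]{Ey} C. Eyral, \emph{Profondeur homotopique et conjecture de Grothendieck}, Ann. Sci. \'Ecole Norm. Sup. 33 (2000).
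\bibitem[Gre98]{Gr} M. Green, \emph{Generic initial ideals}, in Six lectures on commutative algebra, Birkh\"auser (1998).
\bibitem[Gue95]{Gu} M. Guest, \emph{The topology of the space of rational curves on a toric variety}, Acta Math. 174 (1995).
\bibitem[HL90]{HL} H. Hamm and L\^e D\~ung Tr\'ang, \emph{Rectified homotopical depth and Grothendieck conjectures}, in The Grothendieck Festschrift II, Birkh\"auser (1990).
\bibitem[Has24]{HaL} M. Hase-Liu, \emph{A higher genus circle method and an application to geometric Manin's conjecture}, preprint (2024).
\bibitem[KM75]{KM} M. Kato and Y. Matsumoto, \emph{On the connectivity of the Milnor fiber of a holomorphic function at a critical point}, in Manifolds, Tokyo 1973, Univ. Tokyo Press (1975).
\bibitem[Kir86]{Ki} F. Kirwan, \emph{On spaces of maps from Riemann surfaces to Grassmannians and applications to the cohomology of moduli of vector bundles}, Ark. Mat. 24 (1986).
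\bibitem[McD75]{Mc} D. McDuff, \emph{Configuration spaces of positive and negative particles}, Topology 14 (1975).
\bibitem[MP15]{MP} J. Miller and M. Palmer, \emph{Scanning for oriented configuration spaces}, Homology Homotopy Appl. 17 (2015).
\bibitem[Mil68]{Mi} J. Milnor, \emph{Singular points of complex hypersurfaces}, Princeton Univ. Press (1968).
\bibitem[Mos12]{Mo} J. Mostovoy, \emph{Truncated simplicial resolutions and spaces of rational maps}, Q. J. Math. 63 (2012).
\bibitem[Saw24]{Sa} W. Sawin, \emph{The asymptotic in Waring's problem over function fields via a singular locus in the circle method}, preprint (2024).
\bibitem[Sch19]{Sch} S. Schreieder, \emph{Stably irrational hypersurfaces of small slopes}, J. Amer. Math. Soc. 32 (2019).
\bibitem[Seg79]{Se} G. Segal, \emph{The topology of spaces of rational functions}, Acta Math. 143 (1979).
\bibitem[Vas92]{Va} V. Vassiliev, \emph{Complements of discriminants of smooth maps: topology and applications}, Amer. Math. Soc. (1992).
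\end{thebibliography}
}

\end{document}
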